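\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ra}{\rightarrow}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sym}{Sym}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
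\theoremstyle{remark}
\newtheorem{rema}[prop]{Remark}
\newtheorem{ques}[prop]{Question}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{exam}[prop]{Example}
\numberwithin{equation}{section}

\title[Stable rationality of real intersections of quadrics]{Stable rationality of three-dimensional intersections of two real quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a stable rationality construction for quadric surface bundles over nonclosed fields, based on modules over their Clifford algebras. Over the real numbers, it shows that stably rational threefolds are dense among smooth intersections of two quadrics with connected real locus, even in the isotopy classes with no rational members.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Let $X$ be a smooth projective real variety that becomes rational over $\bC$. When is $X$ stably rational over $\bR$? Its real locus has to be nonempty and connected. For surfaces this condition already gives rationality, by Comessatti's theorem, and it does so as well for smooth intersections of two quadrics of dimension four \cite{HKT}. Threefolds behave differently. A smooth complete intersection of two quadrics $X\subset \bP^5$ is rational precisely when it contains a line over the ground field \cite{HT,BW}. Two of Krasnov's isotopy classes, $(4)$ and $(1,2,3)$, consist of real threefolds with connected real locus and no real lines. The obstruction to their rationality is a torsor under the intermediate Jacobian, and the argument does not apply to $X\times \bP^m$. Colliot-Th\'el\`ene, Pirutka, and Scavia \cite{CPS} show that stable rationality can fail for such threefolds over the field of real Puiseux series, and record the problem over $\bR$ as open.

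We prove that the obstruction disappears after stabilization on a dense set of parameters.

\begin{theo}
\label{theo:main}
Among smooth complete intersections of two quadrics $X\subset \bP^5$ over $\bR$ with $X(\bR)$ nonempty and connected, those that are stably rational over $\bR$ are dense in the Euclidean topology. In particular, stably rational irrational threefolds are dense in the isotopy classes $(4)$ and $(1,2,3)$.
\end{theo}

The same method applies to a family for which rationality is unknown.

\begin{theo}
\label{theo:CP}
Let $p\in \bR[t]$ be a cubic polynomial with one real and two nonreal roots. Then the threefold $x^2+y^2+z^2=p(t)$ is stably rational over $\bR$.
\end{theo}

Colliot-Th\'el\`ene and Pirutka \cite{CP} proved universal $\CH_0$-triviality for many of these threefolds. They asked whether the latter are stably rational, singling out $p(t)=t(t^2+1)$.

Both theorems rest on a construction that works over any field of characteristic zero. We say that $X\subset \bP^5$ is of \emph{elliptic type} if it has a rational point and the associated quadric surface bundle is pulled back from a pencil of quadric surfaces by a map $\bP^1\ra \bP^1$ of odd degree; see Definition~\ref{defi:elliptic}.

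\begin{theo}
\label{theo:general}
Let $X\subset \bP^5$ be a smooth complete intersection of two quadrics over a field $k$ of characteristic zero.
\begin{enumerate}
\item $X$ is universally $\CH_0$-trivial if and only if $X\times T$ is rational for some variety $T$ over $k$.
\item If $X$ is of elliptic type then it is stably rational if and only if it is universally $\CH_0$-trivial.
\end{enumerate}
\end{theo}

The model for our argument is the work of Beauville, Colliot-Th\'el\`ene, Sansuc, and Swinnerton-Dyer \cite{BCSS}, where a universal torsor over a surface is shown to be both rational and birational to the product of the surface with a torus. Tschinkel and Zhang \cite{TZ} recently extended this to all quartic del Pezzo surfaces, and obtained stably rational smooth cubic threefolds. Their theorem also applies to our simplest examples, which come from a cover of degree three (Remark~\ref{rema:TZ}). For density we use covers of arbitrarily large degree. We replace the torus by a variety parametrizing constants that are reduced norms on the discriminant curve. The link between zero-cycles and reduced norms is due to Colliot-Th\'el\`ene and Skorobogatov \cite{CSk}, and is also the basis of \cite{CP}. The use of elementary modifications follows the rationality proofs for moduli of bundles on curves; see \cite{KS}. We do not determine all the stably rational members of the two isotopy classes; see Question~\ref{ques:all}.

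Section~\ref{sect:back} collects what we need about quadric surface bundles and modules over quaternion algebras. The main construction is in Section~\ref{sect:con}, and Section~\ref{sect:odd} deduces Theorem~\ref{theo:general} from it. In Section~\ref{sect:real} we turn to $\bR$, where reduced norms are detected by signs and odd-degree covers are found from periods. Theorems~\ref{theo:main} and \ref{theo:CP} are proved in Section~\ref{sect:application}. Section~\ref{sect:extensions} gives explicit examples over other fields.

\section{Geometric background}
\label{sect:back}

Throughout, $k$ has characteristic zero and varieties are integral. Loci defined by equations carry the reduced structure.

\subsection{Reduced norms}
For a quaternion algebra $D$ over a field $K$, let $\Nrd(D)\subset K^*$ be the group of nonzero reduced norms. By results of Pfister and of Merkurjev and Suslin \cite[Th.~12.2]{MS}, the following are equivalent for $h\in K^*$:
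\begin{itemize}
\item $h\in \Nrd(D)$;
\item the form $\langle 1,-h\rangle \otimes \Nrd$ is isotropic;
\item this form is hyperbolic;
\item $(h)\cup [D]=0$ in $H^3(K,\bZ/2)$.
\end{itemize}
If $K'/K$ is finite, the projection formula gives
\begin{equation}
\label{eqn:normprinciple}
\Nm_{K'/K}(\Nrd(D_{K'}))\subset \Nrd(D).
\end{equation}
Thus norms from splitting fields are reduced norms. Since squares are reduced norms, we also get $K^*\cap \Nrd(D_{K'})=\Nrd(D)$ when $[K':K]$ is odd.

\subsection{Quadric surface bundles}
\label{subsect:bundles}
Let $\cE$ be a rank-four bundle on $\bP^1$ and $q:\cE\ra \cO(m)$ a quadratic form whose discriminant has $2g+2$ zeros, all simple, with $g\ge 1$. It defines a quadric surface bundle $\cQ\ra \bP^1$ with smooth total space. Let $\pi:C\ra \bP^1$ be the discriminant double cover, of genus $g$. The even Clifford algebra of $q$ is $\pi_*\cA$, where $\cA$ is an Azumaya algebra of degree two on $C$ \cite{Kuz,ABB}. The sheaf $\pi_*\cA$ has a filtration with quotients
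\begin{equation}
\label{eqn:clifford}
\cO,\quad (\textstyle\bigwedge^2\cE)(-m),\quad (\bigwedge^4\cE)(-2m).
\end{equation}
Let $D$ be the generic fiber of $\cA$, and write $q$ also for the induced form over $k(\bP^1)=k(t)$. We use the following facts \cite[Th.~2.5]{CSk}, \cite[\S 15]{KMRT}:
\begin{enumerate}
\item[(Q1)] The generic fiber of $\cQ\ra \bP^1$ is the restriction of scalars, from $k(C)$ to $k(t)$, of the conic of $D$.
\item[(Q2)] Over $k(C)$, the form $q$ is similar to the norm form of $D$. Hence for any $F/k$ the nonzero values of $q$ over $F(t)$ lie in $k(C)^*\cdot \Nrd(D_{F(C)})$.
\item[(Q3)] Two nondegenerate forms of rank four over $k(t)$ are similar if and only if their even Clifford algebras are isomorphic.
\end{enumerate}

\begin{exam}
\label{exam:X}
Let $X=\{F_1=F_2=0\}\subset \bP^5$ be smooth, with a $k$-point $x$. The pencil $Q_t=tF_1+F_2$ is a form $\cO^6\ra \cO(1)$. It induces a form $q$ on
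$$\cE=x^{\perp}/x\simeq \cO^3\oplus \cO(-1),$$
and $Q_t$ is the sum of $q$ and a hyperbolic plane over $k(t)$. Double projection from $x$ shows that $X$ is birational to $\cQ$, and $X(k)$ is Zariski dense \cite[\S 3]{CSS}. Here $g=2$, and \eqref{eqn:clifford} gives $H^0(C,\cA)=k$.
\end{exam}

\begin{exam}
\label{exam:pencil}
Let $q_0=sG_1+G_2$ be a pencil of quadrics in $\bP^3$ with four distinct singular members. The total space $\cQ_0$ is the blowup of $\bP^3$ along the base curve, so it is rational. Here $g=1$, and again $H^0(\cA)=k$. We write $(E,D_0)$ for $(C,D)$ in this case.
\end{exam}

\begin{exam}
\label{exam:constant}
Let $k=\bR$ and $q=\langle 1,1,1,-p(t)\rangle$, with $p$ a separable quartic having two real roots. Here $g=1$, the real points of $\cQ$ are Zariski dense, and $\cA=\bH\otimes \cO_C$, where $\bH$ denotes Hamilton's quaternions.
\end{exam}

\subsection{Modules}
\label{subsect:modules}
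Let $\cA$ be an Azumaya algebra of degree two on a smooth projective geometrically connected curve $C$ of genus $g$, and let $F/k$ be a field extension. By a \emph{module} we mean a right $\cA$-module $\cI$ on $C_F$ that is locally free of rank four over $\cO$. Over $\bar F$ we may write
$$\cA=\mathcal{E}nd(V),\quad \cI=\mathcal{H}om(V,V'),$$
with $V$ and $V'$ of rank two. The determinant descends to a nondegenerate quadratic form $\Nrd$ on $\cI$, with values in a line bundle.

A \emph{direction} along a reduced divisor $U\subset C_F$ is a right ideal $\ell\subset \cA|_U$ of rank two over $\cO_U$. Equivalently, it is a section over $U$ of the conic bundle of $\cA$. Geometrically, it is a choice of line in $V_P$ for each $P\in U$. Put
$$\cI(U,\ell)=\ker(\cA\ra \cA|_U/\ell)\otimes \cO(U),\quad \text{so that } \cA\subset \cI(U,\ell)\subset \cA(U).$$
The norm on this module takes values in $\cO(U)$, and the norm of the section $1$ has divisor $U$.

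Conversely, suppose that the norm of $a\in H^0(\cI)$ has reduced divisor $U$. The annihilator $\ell(a)$ of $a|_U$ is a direction, and there is a unique isomorphism
\begin{equation}
\label{eqn:hecke}
\cI(U,\ell(a))\stackrel{\sim}{\longrightarrow} \cI,\quad 1\mapsto a.
\end{equation}
Indeed, geometrically $a:V\ra V'$ is the elementary modification determined by its kernels along $U$. These constructions work in families.

Let $L$ be a line bundle on $C$ such that $|L|$ has a reduced member. Let $S_L$ be the variety of pairs $x=(U,\ell)$ with $U\in |L|$ reduced. It is geometrically integral, being fibered in restrictions of scalars of conics over an open subset of $|L|$. We write $\cI_x=\cI(U,\ell)$, choose an equation $s_x\in H^0(L)$ for $U$, and set
$$\nu_x=s_x\cdot \Nrd:\cI_x\ra L.$$
We call $L$ \emph{admissible} if $S_L(k)$ is Zariski dense and $H^1(\cI_x)=0$ for general $x$.

\begin{prop}
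\label{prop:admissible}
In Examples~\ref{exam:pencil} and \ref{exam:constant}, $L=\pi^*\cO(1)$ is admissible and $S_L$ is birational to $\cQ$. In Example~\ref{exam:X}, $L=\pi^*\cO(2)$ is admissible and $S_L$ is stably birational to $X$.
\end{prop}

\begin{proof}
For $1\le j\le g$, all members of $|\pi^*\cO(j)|$ are pulled back from $\bP^1$. By (Q1), $S_{\pi^*\cO(j)}$ is therefore birational to $\Sym^j(\cQ)$, and its $k$-points are dense.

In Example~\ref{exam:X}, two general points of $X$ span a line lying on a unique member of the pencil. Thus $\Sym^2(X)$ is birational over $k$ to the variety of lines on the quadric $Q_t$ over $k(t)$. The variety of pointed lines is a $\bP^1$-bundle over this. It is also fibered over $Q_t$, which is rational over $k(t)$, and by Witt cancellation the generic fiber is the quadric $q=0$. Hence $\Sym^2(X)$ is stably birational to $X$.

To prove the vanishing we may pass to $\bar k$. By Serre duality, $H^1(\cI_x)$ is dual to $\operatorname{Hom}(V',V\otimes \omega_C)$. This is the space of $\theta\in H^0(\cA\otimes \omega_C)$ that kill the chosen line at each point of $U$. For $g=1$, $\theta$ is a scalar in Example~\ref{exam:pencil} and a constant matrix in Example~\ref{exam:constant}. It cannot kill two general lines unless it is zero.

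For $g=2$ we have $h^0(\cA\otimes \omega_C)=4+h^0(\cA)=5$ and $\dim S_L=6$. We count pairs $([\theta],x)$ with $\theta\neq 0$. If $\det\theta\ne 0$ then $U=\dv(\det \theta)$ and $\theta$ determines $x$, so these pairs depend on at most four parameters.

The classes $[\theta]$ with $\det\theta=0$ depend on at most three parameters. Such a $\theta$ cannot vanish on a whole fiber of $\pi$: it would then be a one-form times an element of $H^0(\cA)=\bar k$, and its determinant would be nonzero. Write $U=U_1+U_2$ as a sum of two fibers. If $\theta$ has no zero on $U_i$, it determines the lines there. Otherwise $U_i$ is one of finitely many fibers, and one line is free. Each $U_i$ thus contributes at most one parameter, for a total of at most five. So the pairs do not dominate $S_L$.
\end{proof}

\subsection{The norm condition}
Let $\xi$ be the generic point of $S_L$ and $F=k(S_L)$. Consider the condition
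\begin{enumerate}
\item[(N)] there exist $\gamma\in F^*$ and a nonzero rational section $w$ of $L^{-1}$, defined over $k$, such that $\gamma w s_{\xi}\in \Nrd(D_{F(C)})$.
\end{enumerate}
For a quadric surface bundle and $L=\pi^*\cO(1)$, we have $F=k(\cQ)$. Write $\tau\in F$ for the function $\cQ\ra \bP^1$, keeping $t$ for the function $\pi$ on $C$. Then (N) reads
\begin{equation}
\label{eqn:N}
t-\tau\in F^*\cdot k(C)^*\cdot \Nrd(D_{F(C)}).
\end{equation}

\begin{lemm}
\label{lemm:N}
In Example~\ref{exam:X}, universal $\CH_0$-triviality of $X$ implies \eqref{eqn:N}, and \eqref{eqn:N} implies \textup{(N)} for $\pi^*\cO(2)$.
\end{lemm}

\begin{proof}
The first assertion is contained in \cite[\S 4]{CSk}; we recall the argument. Choose a $k$-point of $\cQ$ over some $\tau_0\neq \infty$. On $\cQ_F$, its difference with the generic point is a sum of divisors of functions $h_i$ on curves $\Gamma_i$. Pushing forward to $\bP^1_F$, we find that $(t-\tau)/(t-\tau_0)$ is a constant times $\prod \Nm_{F(\Gamma_i)/F(t)}(h_i)$, where only the horizontal curves occur. By (Q1), $D$ splits over $F(\Gamma_i)\otimes_{F(t)}F(C)$. So these norms lie in $\Nrd(D_{F(C)})$ by \eqref{eqn:normprinciple}.

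For the second assertion, pull \eqref{eqn:N} back to $k(\cQ\times \cQ)$, take the norm to $k(\Sym^2\cQ)$, and apply \eqref{eqn:normprinciple} again.
\end{proof}

\section{Stable rationality constructions}
\label{sect:con}

Fix $(C,\cA,L)$ as in Section~\ref{subsect:modules}.

\subsection{Isotropic sections}
The next statement is the technical core of the paper. It is essential that the bound does not depend on the field $F$.

\begin{prop}
\label{prop:sections}
There is an integer $a_0$ with the following property. Let $A$ be a line bundle on $C$ of degree $a\ge a_0$. Let $F/k$ be a field extension, $x,x'\in S_L(F)$, and $c\in F^*$. Equip $\cV=\cI_x\oplus \cI_{x'}$ with the form $\psi=\nu_x\perp -c\nu_{x'}$, and put
$$\Sigma=\{v\in H^0(\cV\otimes A): \psi(v)=0\}.$$
Then $H^1(\cV\otimes A)=0$, and $\Sigma$ is geometrically irreducible of dimension
$$e=h^0(\cV\otimes A)-h^0(L\otimes A^2)>0.$$
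If $\psi$ is isotropic over $F(C)$ then $\Sigma$ is rational over $F$.
\end{prop}

\begin{proof}
Below, ``bounded'' means bounded in terms of $(C,\cA,L)$ alone. The vanishing and the positivity of $e$ are clear for large $a$, since $\cV$ contains $\cA^{\oplus 2}$ with torsion quotient. Over $\bar F(C)$ the form $\psi$ is isotropic by Tsen's theorem, so we may assume that it is isotropic over $F(C)$. It is similar to a Pfister form, hence hyperbolic over $F(C)$.

\medskip
\noindent
\emph{Step 1: $\cV$ has a totally isotropic subbundle $W$ of rank four, defined over $F$, whose degree is bounded below.} This is a reduction argument in the style of Cassels and Harder \cite{Harder}. Put
$${\deg}' \cU=\deg \cU-\tfrac12\rk(\cU)\deg L.$$
Let $\kappa=g+\delta$, where $\delta$ is the degree of some closed point of $C$. By Riemann--Roch, every vector bundle $\cU$ on $C_F$ has a line subbundle over $F$ with $\deg'\ge \deg'\cU/\rk \cU-\kappa$.

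Let $\cU$ be a bundle of rank at most eight with a nondegenerate, generically hyperbolic, $L$-valued form. Then $\deg'\cU=0$. Let $N\subset \cU$ be an isotropic line subbundle of maximal degree, and write $\deg'N=-n$. We claim that $n\le 7\kappa$. We may assume $n>0$. Choose a line subbundle $N_1\subset \cU/N$ with $\deg'N_1\ge n/7-\kappa$, and let $\Pi\subset \cU$ be its preimage.

If the form vanishes on $\Pi$, then $\Pi$ contains an isotropic line subbundle with $\deg'\ge -(n+\kappa)/2-\kappa$. Maximality gives $n\le 3\kappa$. Otherwise the form on $\Pi$ is the product of the projection $\Pi\ra N_1$ and a nonzero map $\Pi\ra L\otimes N_1^{-1}$. The kernel of the second map is an isotropic line subbundle with
$${\deg}'\ge {\deg}'\Pi+{\deg}'N_1=-n+2{\deg}'N_1.$$
Maximality gives $\deg'N_1\le 0$, so $n\le 7\kappa$.

Apply the claim to $\cV$, then to $N^{\perp}/N$, and so on. This produces $W$ with $\deg'W\ge -28\kappa$. Put $W'=\cV/W$. The polar form of $\psi$ induces a perfect pairing $\langle\ ,\ \rangle:W\times W'\ra L$.

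\medskip
\noindent
\emph{Step 2: there is a bounded $\mu$ such that $H^1(W\otimes M)=H^1(W'\otimes M)=0$ for all line bundles $M$ on $C_{\bar F}$ of degree at least $\mu$.} For $W'$ this follows from the corresponding statement for $\cV$. If $H^1(W\otimes M)\neq 0$, there is a nonzero map $W\ra \omega_C\otimes M^{-1}$. Its kernel has degree at least $\deg W+\deg M-2g+2$ and embeds in $(\cA\otimes L)^{\oplus 2}$. This bounds $\deg M$ from above.

\medskip
\noindent
\emph{Step 3: a rank estimate.} We work over $\bar F$ and put $H=H^0(L\otimes A^2)$. For $0\ne \lambda\in H^{\vee}$, consider the bilinear form
$$B_{\lambda}(w,z)=\lambda\langle w,z\rangle\quad \text{on } H^0(W\otimes A)\times H^0(W'\otimes A).$$
Let $\Gamma$ be an effective divisor of minimal degree $r\ge 1$ such that $\lambda$ kills $H^0(L\otimes A^2(-\Gamma))$.

Write $L\otimes A^2=M_1\otimes M_2$ with $\deg M_1-\deg M_2\in \{1,2\}$. For large $a$ we have $h^0(M_1)>h^0(M_2)$, so $\lambda$ kills $\sigma\cdot H^0(M_2)$ for some nonzero $\sigma\in H^0(M_1)$. Therefore
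\begin{equation}
\label{eqn:r}
r\le a+\tfrac12\deg L+1.
\end{equation}
For large $a$, it follows that $H$ surjects onto $H^0(L\otimes A^2|_{\Gamma})$. So $\lambda$ is a functional on the latter space, and the $\lambda$ with a given $r$ depend on at most $2r$ parameters.

By minimality of $\Gamma$, this functional kills no nonzero $\cO_{\Gamma}$-submodule. It therefore induces a perfect pairing between the $4r$-dimensional spaces $W\otimes A|_{\Gamma}$ and $W'\otimes A|_{\Gamma}$. By Step 2, global sections span a subspace of codimension at most $4\max(0,r+\mu-a)$ in each of them. Hence
$$\rk B_{\lambda}\ge 4r-8\max(0,r+\mu-a)\ge 2r+2.$$
The second inequality is clear if $r\le a-\mu$. If $r>a-\mu$, it holds for $a$ beyond a bounded value, because $r+\mu-a$ is bounded by \eqref{eqn:r}.

\medskip
\noindent
\emph{Step 4: conclusion.} For $z\in H^0(W'\otimes A)$, let $j(z)$ be the dimension of the cokernel of
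$$\langle \cdot,z\rangle:H^0(W\otimes A)\ra H.$$
This is the dimension of the space of $\lambda$ with $B_{\lambda}(\cdot,z)=0$. By Step 3, the pairs $(\lambda,z)$ with $\lambda\ne 0$ and $B_{\lambda}(\cdot,z)=0$ depend on at most $h^0(W'\otimes A)-2$ parameters. So for $j\ge 1$, the locus $\{j(z)=j\}$ has codimension at least $j+2$.

Choose an $F$-linear splitting $z\mapsto \tilde z$ of the surjection $H^0(\cV\otimes A)\ra H^0(W'\otimes A)$. The equation of $\Sigma$ becomes
$$\langle w,z\rangle=-\psi(\tilde z),\quad w\in H^0(W\otimes A).$$
The fiber over $z$ is either empty or an affine space of dimension $h^0(W\otimes A)-\dim H+j(z)$. The part of $\Sigma$ over $\{j\ge 1\}$ thus has dimension at most $e-2$. Every component of $\Sigma$ has dimension at least $e$. Hence the part over $\{j=0\}$ is dense, and it is a bundle of affine spaces, defined over $F$, over an open subset of $H^0(W'\otimes A)$.
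\end{proof}

\subsection{Multiplier varieties}
For a field extension $F/k$, put
$$\Mult(F)=F^*\cap \Nrd(D_{F(C)}).$$

\begin{defi}
A \emph{multiplier variety} for $(C,D)$ is a variety $T$ with a dominant morphism $c:T\ra \bG_m$ such that
\begin{itemize}
\item $c\in \Mult(k(T))$;
\item the generic fiber is geometrically integral over $k(c)$;
\item the generic fiber becomes rational over every extension $F$ of $k(c)$ with $c\in \Mult(F)$.
\end{itemize}
\end{defi}

These properties are preserved when $k$ is enlarged.

\begin{lemm}
\label{lemm:unique}
Let $T$ and $T'$ be multiplier varieties for two pairs $(C,D)$ and $(C',D')$ having the same groups $\Mult(F)$ for all $F/k$. Then $T$ and $T'$ are stably birational.
\end{lemm}

\begin{proof}
The product of the two generic fibers over $k(c)$ is integral. Its function field is purely transcendental over both $k(T)$ and $k(T')$.
\end{proof}

\begin{lemm}
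\label{lemm:exist}
Let $\deg A\ge a_0$, $x_0\in S_L(k)$, and $x\in S_L(F)$. Suppose that $\gamma s_x/s_{x_0}\in \Nrd(D_{F(C)})$ for some $\gamma\in F^*$. Then
$$T_x=\{(c,b,y)\in \bG_m\times H^0(\cI_x\otimes A)\times H^0(\cI_{x_0}\otimes A):\gamma \nu_x(b)=c\nu_{x_0}(y)\}$$
is a multiplier variety over $F$. In particular, taking $x=x_0$ and $\gamma=1$ gives a multiplier variety over $k$.
\end{lemm}

\begin{proof}
Counting equations shows that each component of $T_x$ has dimension at least $e+1$. By Proposition~\ref{prop:sections}, the fibers over $\bG_m$ are geometrically irreducible of dimension $e$. So $T_x$ is irreducible and dominates $\bG_m$.

Let $F'$ be an extension of $F(c)$. Over $F'(C)$, the form $\gamma\nu_x\perp -c\nu_{x_0}$ is similar to $\langle 1,-c\rangle\otimes \Nrd$, so it is isotropic if and only if $c\in \Mult(F')$. The generic point of $T_x$ provides a nonzero isotropic vector, which gives the first property. The other two follow from Proposition~\ref{prop:sections}.
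\end{proof}

\subsection{The main construction}

\begin{theo}
\label{theo:construction}
Suppose that $L$ is admissible and satisfies \textup{(N)}. Then $S_L\times T$ is stably rational for every multiplier variety $T$.
\end{theo}

\begin{proof}
Let $S\subset S_L$ be a dense open set on which $H^1(\cI_x)=0$ and the equations $s_x$ are chosen regularly. Put $F=k(S)$, with generic point $\xi$. Condition (N) is an identity in $D\otimes k(S\times C)$, which we may specialize at a general $x_0\in S(k)$. Dividing the identity by its specialization, we obtain $\gamma\in F^*$ with
\begin{equation}
\label{eqn:ratio}
\gamma s_{\xi}/s_{x_0}\in \Nrd(D_{F(C)}).
\end{equation}

Choose $A$ of degree at least $a_0$ such that $\cI_{x_0}\otimes A$ is globally generated. Let $Y\subset H^0(\cI_{x_0}\otimes A)$ be the open set of $y$ for which $\nu_{x_0}(y)$ is nonzero and has reduced divisor $U_y$. It is nonempty by Bertini's theorem. Define
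$$Z=\{(x,c,b,y): x\in S,\ c\in \bG_m,\ b\in H^0(\cI_x\otimes A),\ y\in Y,\ \nu_x(b)=c\nu_{x_0}(y)\}.$$
We analyze $Z$ through two projections.

\medskip
\noindent
\emph{Projection to $x$.} If we drop the requirement $y\in Y$, we get a locus whose fibers over $S\times \bG_m$ are geometrically irreducible of the expected dimension. As in Lemma~\ref{lemm:exist}, this locus is irreducible and dominates $S\times \bG_m$. Its open subset $Z$ is nonempty, as it contains the points $(x_0,1,y,y)$. After rescaling $c$ by $\gamma$, the generic fiber of $Z\ra S$ is thus birational to $T_{\xi}$. This is a multiplier variety over $F$, by \eqref{eqn:ratio} and Lemma~\ref{lemm:exist}. By Lemma~\ref{lemm:unique} it is stably birational to $T_F$. Hence $Z$ is stably birational to $S\times T$.

\medskip
\noindent
\emph{Projection to $y$.} Let $Y'$ be the variety of pairs $(y,\ell)$, with $y\in Y$ and $\ell$ a direction along $U_y$. The generic fiber of $Y'\ra Y$ is the restriction of scalars of a conic, and this conic has the point $\ell(y)$. So $Y'$ is rational. To $(y,\ell)$ we attach the module
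$$\cJ=\cI(U_y,\ell)\otimes A^{-1},$$
whose norm takes values in a line bundle isomorphic to $L$. Over the open subset of $Y'$ where $H^1(\cJ)=0$, the spaces $H^0(\cJ)$ form a vector bundle $Y''$.

Given $(x,c,b,y)\in Z$, put $\ell=\ell(b)$. Then \eqref{eqn:hecke} identifies $\cI(U_y,\ell)$ with $\cI_x\otimes A$, hence $\cJ$ with $\cI_x$. In particular $H^1(\cJ)=0$, and the section $1$ of $\cI_x$ becomes a section $a$ of $\cJ$. This defines a morphism
$$Z\ra Y'',\quad (x,c,b,y)\mapsto (y,\ell,a).$$

Conversely, take $(y,\ell,a)\in Y''$ such that the norm of $a$ has reduced divisor $U$ and $x=(U,\ell(a))$ lies in $S$. These conditions are open. Now \eqref{eqn:hecke} identifies $\cI_x$ with $\cJ$, and the section $1$ of $\cJ\otimes A$ becomes a section $b$ of $\cI_x\otimes A$. Both $\nu_x(b)$ and $\nu_{x_0}(y)$ have divisor $U_y$, so their ratio is a constant $c$.

The two constructions are mutually inverse, by the uniqueness in \eqref{eqn:hecke}. Thus $Z$ is birational to $Y''$, which is rational.
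\end{proof}

\section{Applying covers of odd degree}
\label{sect:odd}

\begin{defi}
\label{defi:elliptic}
Let $X$ and $q$ be as in Example~\ref{exam:X}. We say that $X$ is of \emph{elliptic type} if $q$ is similar over $k(t)$ to $\varphi^*q_0$, where $q_0$ is a pencil as in Example~\ref{exam:pencil} and $\varphi\in k(t)$ has odd degree $n$.
\end{defi}

In this case $k(C)=k(E)\otimes_{k(s)}k(t)$, with $s=\varphi(t)$. We obtain a morphism $f:C\ra E$ of degree $n$ that commutes with the covering involutions, and $D\simeq f^*D_0$.

\begin{prop}
\label{prop:elliptic}
If $X$ is of elliptic type and \eqref{eqn:N} holds, then $X$ is stably rational.
\end{prop}

\begin{proof}
We first apply Theorem~\ref{theo:construction} to the pencil. Let $(\sigma,v)$ be the generic point of $\cQ_0$. Then
$$q_0(v)=sG_1(v)+G_2(v)=(s-\sigma)G_1(v),\quad G_1(v)\neq 0.$$
By (Q2), condition \eqref{eqn:N} holds for $\cQ_0$. Let $T_0$ be a multiplier variety for $(E,D_0)$. By Proposition~\ref{prop:admissible} and Theorem~\ref{theo:construction}, $\cQ_0\times T_0$ is stably rational. Since $\cQ_0$ is rational, $T_0$ is stably rational.

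For every $F/k$, the extension $F(C)/F(E)$ has odd degree. So $(C,D)$ and $(E,D_0)$ have the same groups $\Mult(F)$, and $T_0$ is a multiplier variety for $(C,D)$ as well. Proposition~\ref{prop:admissible}, Lemma~\ref{lemm:N}, and Theorem~\ref{theo:construction}, now with $L=\pi^*\cO(2)$, show that $X\times T_0$ is stably rational. Hence so is $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:general}]
Suppose that $X$ is universally $\CH_0$-trivial. It has a zero-cycle of degree one, hence a rational point, by the theorems of Amer and Springer \cite[\S 3.1]{HKT}. Lemma~\ref{lemm:N} gives \eqref{eqn:N} and (N). By Proposition~\ref{prop:admissible} and Theorem~\ref{theo:construction}, $X\times T$ is stably rational for a multiplier variety $T$. It becomes rational once we multiply $T$ by a projective space. If $X$ is of elliptic type, Proposition~\ref{prop:elliptic} shows that $X$ is stably rational.

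Conversely, if $X\times T$ is rational then $X$ is retract rational, hence universally $\CH_0$-trivial. This applies in particular when $X$ is stably rational.
\end{proof}

The criterion can be read off from $\varphi$. Write $\varphi=\varphi_1/\varphi_0$ with $\varphi_0,\varphi_1$ coprime polynomials, and define the B\'ezoutian $\beta$ by
$$\varphi_1(t)\varphi_0(\tau)-\varphi_1(\tau)\varphi_0(t)=(t-\tau)\beta(t,\tau).$$

\begin{prop}
\label{prop:bezout}
Let $X$ be of elliptic type and $F=k(\cQ)$. If $\beta$ lies in $F^*\cdot \Nrd(D_{F(C)})$, then $X$ is stably rational.
\end{prop}

\begin{proof}
The member of the pencil $q_0$ at $s=\varphi(\tau)$ is isotropic over $F$. Choose an isotropic vector $v$ with $G_1(v)\neq 0$. Then
$$(\varphi^*q_0)(v)=(\varphi(t)-\varphi(\tau))G_1(v)=\frac{(t-\tau)\,\beta\, G_1(v)}{\varphi_0(t)\varphi_0(\tau)}.$$
Together with (Q2), this gives \eqref{eqn:N}, and Proposition~\ref{prop:elliptic} applies.
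\end{proof}

\section{Signs and periods}
\label{sect:real}

We now take $k=\bR$.

\subsection{Isotopy classes}
\label{subsect:isotopy}
By \cite[Prop.~5.1]{HKT} and \cite{Kra}, a smooth $X\subset \bP^5$ with nonempty connected real locus contains a real line unless it lies in the class $(4)$ or $(1,2,3)$. In these two classes the discriminant has four and six real zeros, respectively. On the intervals between them, the absolute value of the signature of $q$ is, in cyclic order,
$$4,2,0,2\quad \text{and}\quad 4,2,0,2,0,2.$$
The ovals of $C(\bR)$ lie over the intervals where this value is $0$ or $4$. The algebra $D$ is nonsplit exactly over the interval where it is $4$.

Thus, both here and in Example~\ref{exam:constant}, the set where $q$ is definite is an open interval. Denote its closure by $I$, and choose the coordinate $t$ so that $\infty\notin I$. The algebra $D$ is nonsplit along the oval $O=\pi^{-1}(I)$ and split at all other real points of $C$.

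\subsection{Reduced norms from signs}
Let $\iota$ be the involution of $\pi:C\ra \bP^1$. We write points of $C\times C$ as $(P,P')$, with $t=\pi(P)$ and $\tau=\pi(P')$. For a rational function $u$ on $C\times C$, its norm to $C\times \bP^1$ is
$$\Nm(u)(P,\tau)=u(P,P')\,u(P,\iota P').$$

\begin{lemm}
\label{lemm:signs}
Let $h\in \bR(C\times \bP^1)^*$ and $u\in \bR(C\times C)^*$. Suppose that for all real $(P,\tau)$ outside some curve,
$$\big(P\in O \text{ and } h(P,\tau)<0\big)\iff \big(\tau\in I \text{ and } \Nm(u)(P,\tau)<0\big).$$
Then $h\in \Nrd(D_{F(C)})$, where $F=\bR(\cQ)$.
\end{lemm}

\begin{proof}
Let $D_1$ and $D_2$ be the pullbacks of $D$ from the first and second factors. We claim that
$$(h)\cup [D_1]=\Cor\big((u)\cup [D_2]\big)\quad \text{in } H^3(\bR(C\times \bP^1),\bZ/2).$$
At a general real point, the left side is nonzero exactly under the first condition of the lemma. The value of the right side is the sum of the values of $(u)\cup [D_2]$ at the real points of the fiber. It is nonzero exactly when $\tau\in I$ and one, but not both, of the two values of $u$ is negative. This is the second condition.

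By the Artin--Lang theorem, the two classes therefore agree over every real closure. For the function field of a real variety of dimension $d$, classes in $H^j(\,\cdot\,,\bZ/2)$ with $j>d$ are determined by their restrictions to real closures \cite[\S 1]{CPar}. This proves the claim.

By (Q1), $D_2$ splits over $F\otimes_{\bR(\tau)}\bR(C)$. Corestriction commutes with base change, so the right side vanishes over $F(C)$. Hence $(h)\cup [D]=0$ there.
\end{proof}

\begin{lemm}
\label{lemm:SW}
Let $\Gamma$ be a real divisor on $C\times C$ such that $\cO(\Gamma)$ is topologically trivial along $C(\bR)\times O$. Then there exists $u\in \bR(C\times C)^*$ with $\dv(u)=\Gamma$ in a Zariski neighborhood of $C(\bR)\times O$.
\end{lemm}

\begin{proof}
The real locus of $C\times C$ lies in an affine open set, on which $\cO(-\Gamma)$ is generated by finitely many sections. A nowhere vanishing continuous section along the compact set $C(\bR)\times O$ is a combination of these with continuous coefficients. Approximate the coefficients by regular functions, using the Stone--Weierstrass theorem. The resulting section $u$ of $\cO(-\Gamma)$ generates it at each point of $C(\bR)\times O$.
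\end{proof}

\begin{prop}
\label{prop:realelliptic}
Every real $X\subset \bP^5$ of elliptic type with $X(\bR)$ connected is stably rational.
\end{prop}

\begin{proof}
We may assume that $X$ has no real line, so that Section~\ref{subsect:isotopy} applies. By convexity, the definite members of the pencil $q_0$ form an interval. Let $I_0$ be its closure and $E^0\subset E(\bR)$ the oval above it. Since $q$ is similar to $\varphi^*q_0$, the set of real $t$ with $\varphi(t)\in I_0$ differs from $I$ by a finite set. So $O$ is the only oval of $C(\bR)$ mapping to $E^0$. As $n$ is odd, a general point of $E^0$ has an odd number of preimages in $O$.

Let $\Delta$ be the diagonal, and consider the effective divisor
$$\Gamma=C\times_EC-\Delta\subset C\times C.$$
It does not meet $O'\times O$ for any oval $O'\neq O$. On the torus $O\times O$, it meets general circles $\{P\}\times O$ and $O\times \{P'\}$ in an even number of points. Hence $\cO(\Gamma)$ is topologically trivial along $C(\bR)\times O$. Choose $u$ as in Lemma~\ref{lemm:SW}. We check the hypothesis of Lemma~\ref{lemm:signs} for $h=\pm\beta$, in three regions.

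On $O'\times O$, the function $u$ has constant sign, so $\Nm(u)>0$. Both conditions of the lemma fail there.

Away from $t=\infty$ and $\tau=\infty$, the divisor $\Gamma+(1\times \iota)\Gamma$ is the pullback of $\{\beta=0\}$. So $\Nm(u)/\beta$ is regular and nowhere zero on $O\times O$. Choose the sign in $h=\pm \beta$ so that $\Nm(u)/h>0$ there. The two conditions then agree for $P\in O$ and $\tau\in I$.

It remains to show that $h\ge 0$ for $t\in I$ and $\tau\notin I$. Let $I'$ be the closure of $\bP^1(\bR)\setminus I$. We may regard $\beta$ as a form of even degree $n-1$ in $\tau$, so its sign makes sense on the rectangle $I\times I'$. A zero in this rectangle satisfies $\varphi(\tau)=\varphi(t)\in I_0$. This leaves finitely many $\tau$, and then finitely many $t$. So $h$ does not change sign on $I\times I'$. When $\tau$ is an endpoint of $I$ we have $P'=\iota P'$ and $\Nm(u)=u^2$, so the sign is positive.

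Thus $\pm\beta\in \Nrd(D_{F(C)})$, and Proposition~\ref{prop:bezout} applies.
\end{proof}

\subsection{Elliptic subcovers from periods}

\begin{prop}
\label{prop:dense}
Threefolds of elliptic type are dense in the isotopy classes $(4)$ and $(1,2,3)$.
\end{prop}

\begin{proof}
The map taking $(F_1,F_2)$ to the binary sextic $\det(Q_t)$ is a submersion wherever the sextic has distinct roots. This is seen by diagonalizing the pencil over $\bC$. So it suffices to find arbitrarily small real deformations of the sextic for which $X$ is of elliptic type.

\medskip
\noindent
\emph{A homology basis.} Let $O'\neq O$ be an oval, and let $J$ be an interval joining $I$ to $\pi(O')$ with no branch points in its interior. Put $\mathsf a_1=O$ and $\mathsf b_1=\pi^{-1}(J)$. Join the two remaining branch points by a conjugation-invariant arc disjoint from $I\cup J\cup \pi(O')$, and let $\mathsf a_2$ be its preimage.
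\begin{itemize}
\item In class $(1,2,3)$ the arc is a real interval, and $\mathsf a_2$ is the third oval $O''$.
\item In class $(4)$ the arc crosses the real line once, at a point with no real preimage. Complex conjugation acts freely on the circle $\mathsf a_2$, preserving its orientation.
\end{itemize}
In both cases, conjugation fixes the classes $\mathsf a_1,\mathsf a_2$ and reverses $\mathsf b_1$. Orient these cycles and complete them to a symplectic basis with a class $\mathsf b_2$. In class $(1,2,3)$ we take for $\mathsf b_2$ the preimage of the gap between $\pi(O')$ and $\pi(O'')$.

Let $\eta_1,\eta_2$ be the holomorphic differentials with $\int_{\mathsf a_i}\eta_j=\delta_{ij}$. They are real, so their periods over $\mathsf b_1$ are purely imaginary. By the symmetry of the period matrix, the periods of $\eta_1$ over $\mathsf a_1,\mathsf a_2,\mathsf b_1,\mathsf b_2$ are
$$1,\quad 0,\quad i\rho_1,\quad i\rho_2,\qquad \rho_1>0,\ \rho_2\in \bR.$$

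\medskip
\noindent
\emph{The cover.} The ratio $\rho_2/\rho_1$ is a ratio of entries of the period matrix, so it extends holomorphically to nearby complex sextics. It is nonconstant, because the period map is open in genus two. Hence it is nonconstant on every neighborhood in the space of real sextics. After an arbitrarily small deformation we may assume that
$$\rho_2/\rho_1=m/n,\quad \gcd(m,n)=1,\quad m \text{ even},\quad n>0 \text{ odd}.$$

The periods of $\eta_1$ then generate the lattice $\Lambda=\bZ+\bZ\, i\rho_1/n$. Integrating $\eta_1$ from the ramification point $\mathsf a_1\cap \mathsf b_1$ gives a real morphism
$$f:C\ra E=\bC/\Lambda,\quad f\circ \iota=-f.$$
By Riemann's bilinear relation, $\frac{i}{2}\int_C\eta_1\wedge \bar\eta_1=\rho_1$. Since $\Lambda$ has covolume $\rho_1/n$, the degree of $f$ is $n$.

The real locus of $E$ has two components, $E^0=\bR/\bZ$ and $E^1=E^0+i\rho_1/2n$. We have $f(O)\subset E^0$. Crossing $J$ adds $\pm i\rho_1/2$, so $f(O')\subset E^1$ because $n$ is odd. In class $(1,2,3)$, crossing the next gap adds $\pm i\rho_2/2$, which lies in $\Lambda$ because $m$ is even. So $f(O'')\subset E^1$ as well.

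\medskip
\noindent
\emph{The pencil.} The map $f$ descends to $\varphi:\bP^1\ra E/\!\pm 1\simeq \bP^1$, of degree $n$. The four branch points of $E\ra \bP^1$ are real. Choose the coordinate $s$ so that $\infty$ is interior to the image of $E^0$. Then $E$ is given by $y^2=\prod_j(s-b_j)$, and it is the discriminant curve of
$$q_0=\langle s-b_1,s-b_2,s-b_3,s-b_4\rangle.$$
The algebra $D_0$ is nonsplit along $E^0$ and split along $E^1$. So $D$ and $f^*D_0$ are both nonsplit exactly along $O$. By Witt's theorem \cite{Witt}, a quaternion algebra over $\bR(C)$ is determined by the real points at which it splits. Thus $D\simeq f^*D_0$, and $q$ is similar to $\varphi^*q_0$ by (Q3).
\end{proof}

\section{Application of the constructions}
\label{sect:application}

\subsection{Proof of Theorem~\ref{theo:main}}
Outside the classes $(4)$ and $(1,2,3)$, $X$ contains a real line and is rational. In these two classes, threefolds of elliptic type are dense by Proposition~\ref{prop:dense} and stably rational by Proposition~\ref{prop:realelliptic}. They contain no real lines, so they are irrational \cite{HT,BW}. \qed

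\subsection{Proof of Theorem~\ref{theo:CP}}
After a projective change of the coordinate $t$ and a rescaling of $x,y,z$, we may assume that $p$ is a separable quartic that is negative exactly on the interior of $I=[b,b']$. We are then in Example~\ref{exam:constant}, and $C(\bR)=O$.

Since $C$ has a real point, a form over $F$ that is isotropic over $F(C)$ is isotropic over $F$. Therefore $\Mult(F)=\Nrd(\bH_F)$. The group of units of $\bH$, with the function $c=\Nrd$, is thus a multiplier variety: the fibers of $c$ are smooth affine quadrics, which are rational as soon as they have a point. This multiplier variety is rational. By Proposition~\ref{prop:admissible} and Theorem~\ref{theo:construction}, it remains to verify \eqref{eqn:N}.

Let $P_0\in O$ be the point over $b$, and put
$$\Gamma=\Delta-\{P_0\}\times C-C\times \{P_0\}.$$
The bundle $\cO(\Gamma)$ is topologically trivial on the torus $O\times O$. Choose $u$ as in Lemma~\ref{lemm:SW}. Near the torus, the divisor of $\Nm(u)/(t-\tau)$ is $-2(\{P_0\}\times C+C\times \{P_0\})$, so this function does not change sign. At $\tau=b'$ we have $\Nm(u)=u^2$ and $t\le \tau$. Hence $\Nm(u)$ has the sign of $\tau-t$ on $O\times O$.

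Put $h=(\tau-t)(\tau-b)$. For $t\in I$, this is positive when $\tau\notin I$, and has the sign of $\tau-t$ when $\tau$ is interior to $I$. By Lemma~\ref{lemm:signs}, $h\in \Nrd(D_{F(C)})$. Since $\tau-b\in F^*$, we obtain \eqref{eqn:N}. \qed

\begin{rema}
The proof uses the archimedean property of $\bR$, through Lemma~\ref{lemm:SW}. Over the field of real Puiseux series, Benoist and Pirutka \cite{BP} construct threefolds of the kind studied in \cite{CP} that have connected real locus and are not universally $\CH_0$-trivial.
\end{rema}

\section{Extensions and more general fields}
\label{sect:extensions}

Let $k$ be any field of characteristic zero. For a suitable cover of degree three, the B\'ezoutian is visibly a reduced norm.

\begin{exam}
\label{exam:explicit}
For $a\in k^*$, let $X_a\subset \bP^5$ be defined by
\begin{align*}
F_1&=a(x_1^2+3x_2^2)+x_4^2+2x_3x_5-3x_5^2,\\
F_2&=x_0^2-2a(x_1^2-3x_2^2)-2x_3x_4.
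\end{align*}
It is smooth and contains the point $[0,0,0,1,0,0]$. We find
$$q=\langle 1,\ a(t-2),\ 3a(t+2),\ t^3-3t\rangle.$$
Put $\varphi=t^3-3t$, so that $\varphi\mp 2=(t\mp 2)(t\pm 1)^2$. Then $q\simeq \varphi^*q_0$, where
$$q_0=\langle 1,\ a(s-2),\ 3a(s+2),\ s\rangle.$$
The norm form of $D$ is $\langle 1,a(t-2),3a(t+2),3(t^2-4)\rangle$. It represents
$$\beta=t^2+t\tau+\tau^2-3=(\tau+t/2)^2+\tfrac34(t^2-4).$$
By Proposition~\ref{prop:bezout}, $X_a$ is stably rational over $k$.

By the theorems of Amer and Springer, $X_a$ contains a line over $k$ if and only if the base curve of $q_0$ has a $k$-point. This curve is
$$y_3^2=-a(y_1^2+3y_2^2),\quad y_0^2=2a(y_1^2-3y_2^2).$$
It has no point if $a$ is positive for some ordering of $k$. It also has none if $a$ has odd order for a discrete valuation of residue characteristic different from $2$ and $3$. Indeed, for a solution with $(y_1,y_2)$ primitive, both $y_1^2\pm 3y_2^2$ would lie in the maximal ideal, which is impossible.

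In these cases $X_a$ is irrational \cite{BW}. We obtain stably rational irrational intersections of two quadrics over every finitely generated field of characteristic zero, over $\bQ_p$ for $p\ge 5$, and over $\bC((z))$.
\end{exam}

\begin{rema}
\label{rema:TZ}
The stable rationality of $X_a$ can also be deduced from \cite{TZ}. Regard the affine equation
$$x^2+a(t-2)y^2+3a(t+2)z^2+t^3-3t=0$$
as a cubic surface over $k(x)$. Up to its coefficients, this is the surface that Tschinkel and Zhang use to construct their cubic hypersurfaces of type $I_1$.
\end{rema}

By Theorem~\ref{theo:construction}, a universally $\CH_0$-trivial $X\subset \bP^5$ is stably rational exactly when its multiplier variety is. We have verified the latter only for elliptic type.

\begin{ques}
\label{ques:all}
Is every universally $\CH_0$-trivial smooth intersection of two quadrics in $\bP^5$ stably rational? Over $\bR$, is every stably rational member of the classes $(4)$ and $(1,2,3)$ of elliptic type?
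\end{ques}

\begin{thebibliography}{BCSS85}

\bibitem[ABB14]{ABB}
A.~Auel, M.~Bernardara, and M.~Bolognesi.
Fibrations in complete intersections of quadrics, Clifford algebras, derived categories, and rationality problems.
{\em J. Math. Pures Appl.}, 102(1):249--291, 2014.

\bibitem[BCSS85]{BCSS}
A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, and P.~Swinnerton-Dyer.
Vari\'et\'es stablement rationnelles non rationnelles.
{\em Ann. of Math.}, 121(2):283--318, 1985.

\bibitem[BP24]{BP}
O.~Benoist and A.~Pirutka.
On the rationality of some real threefolds, 2024. Preprint.

\bibitem[BW23]{BW}
O.~Benoist and O.~Wittenberg.
Intermediate Jacobians and rationality over arbitrary fields.
{\em Ann. Sci. \'Ec. Norm. Sup\'er.}, 56(4):1029--1084, 2023.

\bibitem[CP90]{CPar}
J.-L.~Colliot-Th\'el\`ene and R.~Parimala.
Real components of algebraic varieties and \'etale cohomology.
{\em Invent. Math.}, 101:81--99, 1990.

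\bibitem[CP24]{CP}
J.-L.~Colliot-Th\'el\`ene and A.~Pirutka.
Certaines fibrations en surfaces quadriques r\'eelles, 2024.
\texttt{arXiv:2406.00463}.

\bibitem[CPS25]{CPS}
J.-L.~Colliot-Th\'el\`ene, A.~Pirutka, and F.~Scavia.
Vari\'et\'es r\'eelles semi-alg\'ebriquement connexes non stablement rationnelles, 2025.
\texttt{arXiv:2505.21477}.

\bibitem[CSS87]{CSS}
J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, and P.~Swinnerton-Dyer.
Intersections of two quadrics and Ch\^atelet surfaces. I.
{\em J. Reine Angew. Math.}, 373:37--107, 1987.

\bibitem[CS93]{CSk}
J.-L.~Colliot-Th\'el\`ene and A.~N.~Skorobogatov.
Groupe de Chow des z\'ero-cycles sur les fibr\'es en quadriques.
{\em $K$-Theory}, 7:477--500, 1993.

\bibitem[Har69]{Harder}
G.~Harder.
Minkowskische Reduktionstheorie \"uber Funktionenk\"orpern.
{\em Invent. Math.}, 7:33--54, 1969.

\bibitem[HKT21]{HKT}
B.~Hassett, J.~Koll\'ar, and Yu.~Tschinkel.
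Rationality of even-dimensional intersections of two real quadrics, 2021.
\texttt{arXiv:2101.08931}.

\bibitem[HT21]{HT}
B.~Hassett and Yu.~Tschinkel.
Rationality of complete intersections of two quadrics over nonclosed fields.
{\em Enseign. Math.}, 67(1-2):1--44, 2021. With an appendix by J.-L.~Colliot-Th\'el\`ene.

\bibitem[KS99]{KS}
A.~King and A.~Schofield.
Rationality of moduli of vector bundles on curves.
{\em Indag. Math.}, 10(4):519--535, 1999.

\bibitem[KMRT98]{KMRT}
M.-A.~Knus, A.~Merkurjev, M.~Rost, and J.-P.~Tignol.
{\em The book of involutions}.
Amer. Math. Soc., Providence, RI, 1998.

\bibitem[Kra18]{Kra}
V.~A.~Krasnov.
On the intersection of two real quadrics.
{\em Izv. Math.}, 82(1):91--139, 2018.

\bibitem[Kuz08]{Kuz}
A.~Kuznetsov.
Derived categories of quadric fibrations and intersections of quadrics.
{\em Adv. Math.}, 218(5):1340--1369, 2008.

\bibitem[MS82]{MS}
A.~S.~Merkurjev and A.~A.~Suslin.
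$K$-cohomology of Severi--Brauer varieties and the norm residue homomorphism.
{\em Izv. Akad. Nauk SSSR Ser. Mat.}, 46(5):1011--1046, 1982.

\bibitem[TZ26]{TZ}
Yu.~Tschinkel and Zh.~Zhang.
Universal torsors over quartic del Pezzo surfaces and stable rationality, 2026.
\texttt{arXiv:2608.20029}.

\bibitem[Wit34]{Witt}
E.~Witt.
Zerlegung reeller algebraischer Funktionen in Quadrate. Schiefk\"orper \"uber reellem Funktionenk\"orper.
{\em J. Reine Angew. Math.}, 171:4--11, 1934.

\end{thebibliography}

\end{document}
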